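\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[SPDEs without stochastic parabolicity]{Harnack inequality and H\"older continuity for SPDEs without stochastic parabolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a De Giorgi--Nash--Moser theory for stochastic partial differential equations with nonrandom coefficients and divergence-free gradient noise, without the stochastic parabolicity condition. In particular, pure transport equations are allowed. We assume instead an ellipticity condition on pairs of points, which may degenerate like $|x-y|^\xi$ on the diagonal. The noise need not be homogeneous or isotropic, and it may be finite dimensional. For $\xi<2$ we prove supremum estimates and a two-sided law for the dissipation of energy. For $\xi<1$ we prove Harnack's inequality and almost sure H\"older continuity, uniformly in the molecular diffusivity. For $\xi>1$ Harnack's inequality fails.
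\end{abstract}

\maketitle

\section{Introduction}

By the work of De Giorgi, Nash, and Moser (\cite{DeG}, \cite{Nash}, \cite{Mos}), solutions of parabolic equations in divergence form are bounded, obey Harnack's inequality, and are H\"older continuous. The only information used about the coefficients is a two-sided bound on a quadratic form. This is what separates their theory from the earlier one, which rested on explicit formulas and on perturbations of them.

For the stochastic partial differential equation (SPDE)
\begin{equation}\label{SPDE}
du_t=\D_i(a^{ij}_t\D_ju_t)\,dt+\sigma^{ik}_t\D_iu_t\,dw^k_t
\end{equation}
the usual substitute for ellipticity is the stochastic parabolicity condition
\begin{equation}\label{parab}
2a-\sigma\sigma^*\geq\lambda I,\qquad\lambda>0.
\end{equation}
Under \eqref{parab}, with bounded predictable coefficients, Dareiotis and Gerencs\'er proved boundedness of the solutions in \cite{DG15}. In \cite{DG17} they obtained local supremum estimates, a weak Harnack inequality, and almost sure continuity at each fixed point. H\"older continuity was shown for noise of order zero in \cite{DDH} and \cite{HWW}, and for $\sigma$ of class $C^{3+\delta}$ in \cite{ASV}, where rough gradient noise is posed as an open problem. These arguments are driven by the term $\lambda\|\nabla u\|_2^2$ in the energy inequality and give nothing as $\lambda\to0$.

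The limit $\lambda\to0$, however, is the one that matters for turbulent transport. If the vector fields $\sigma^k$ are divergence free and $2a=\sigma\sigma^*$, then \eqref{SPDE} is the It\^o form of the transport equation $du=\sigma^k\cdot\nabla u\circ dw^k$. For smooth $\sigma$ it merely rearranges its initial value, but for rough $\sigma$ it can dissipate and regularize. This has been studied in Kraichnan's model (\cite{Kra}, \cite{BGK}, \cite{LJR}). Dissipation uniform in the diffusivity was proved in \cite{Row1}, and a gain of $L_2$-based regularity in \cite{GGM}, \cite{DGP}, and \cite{Row2}. The paper \cite{DGP} also contains an $L_2$--$L_\infty$ estimate and identifies the exact Besov regularity. These works assume that the noise is spatially homogeneous, so that the correlation function solves an explicit equation in $x-y$; in this sense they are the constant coefficient theory. They do not give continuity or pointwise lower bounds. For regularization by time-independent random flows, see \cite{ABK}.

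In the present paper we show that a two-sided bound on a quadratic form is again enough. The form lives on pairs of points $(x,y)$. Condition \eqref{parab} says that it is uniformly elliptic, and we allow it to degenerate like $|x-y|^\xi$. For all $\xi<2$ we obtain supremum estimates and the exact relation between dissipation and regularity (Theorem \ref{thm:sup}). Our main results are Harnack's inequality and H\"older continuity for $\xi<1$ (Theorems \ref{thm:harnack} and \ref{thm:holder}). For $\xi>1$ Harnack's inequality fails for \emph{every} admissible transport noise (Theorem \ref{thm:finite}). Since no symmetry is needed, finitely many Brownian shear flows already produce all of these effects (Theorem \ref{thm:shear}). The case $\xi=0$ answers the question of \cite{ASV} for nonrandom, bounded, measurable, divergence-free noise and nonrandom symmetric $a$. We do not recover the whole setting of \cite{DG17}, where the coefficients are random and the noise may be compressible, and we leave the case $\xi=1$ open.

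The proofs combine several known ideas. Heat kernel bounds for the degenerate correlation operators of Kraichnan's model were used in \cite{Hak} and \cite{Row1}. We obtain them for general coefficients from the theory of Grigor'yan, Saloff-Coste, and Sturm. Inserted into the fluctuation--dissipation relation (see \cite{DE}), they give a nonlocal energy inequality that replaces the missing term $\lambda\|\nabla u\|_2^2$. It gains $1-\xi/2$ derivatives, also for subsolutions. When $\xi<1$ this is too much for an indicator function, and so De Giorgi's isoperimetric argument can be run. We localize it with a cutoff that is itself a solution, which avoids following the flow with a moving cylinder. The passage to continuity uses Nash's overlap argument, with a weight as in Harris' theorem \cite{HM}. The proof of Theorem \ref{thm:finite} is a dyadic argument in the spirit of \cite{Dav}.

We use the following notation. Let $d\geq2$ and $\T^d=\R^d/\Z^d$. For $x\in\T^d$, $|x|$ is the distance to $0$, and $B(x,r)$ is a ball in $\T^d$. The Lebesgue measure of a set $A$ is $|A|$ and its indicator is $I_A$. The norm in $L_q$ is $\|\cdot\|_q$, the operator norm from $L_q$ to $L_{q'}$ is $\|\cdot\|_{q\to q'}$, and $(\cdot,\cdot)$ is the inner product in $L_2(\T^d)$. The mean of $f$ is $\bar f$, and
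$$
\omega_h(f)=\sup_{|z|\leq h}\|f(\cdot+z)-f\|_2 .
$$
The $w^k$ are independent Wiener processes on a complete probability space, and repeated indices are summed. Unless other dependence is indicated, the positive constants $c$ and $C$ depend only on $d$ and on the numbers $\xi$, $\Lambda$ of Assumption \ref{as}. We write $A\asymp B$ for $cB\leq A\leq CB$.

Section 2 contains the assumptions and the results. In Section 3 we construct the fundamental solution and estimate its second moments. The theorems are proved in Section 4.

\section{Formulation and main results}

For $x,y\in\T^d$ and $\eta,\eta'\in\R^d$ set
$$
Q_t(x,y;\eta,\eta')=2a_t(x)\eta\cdot\eta+2a_t(y)\eta'\cdot\eta'+2\sum_k(\sigma^k_t(x)\cdot\eta)(\sigma^k_t(y)\cdot\eta').
$$

\begin{assumption}\label{as}
The coefficients are nonrandom Borel functions on $[0,\infty)\times\T^d$, the matrix $a$ is symmetric, $\sigma^i$ takes values in $l_2$, and $\dv\sigma^k_t=0$ in the sense of distributions. There are $\xi\in[0,2)$, $\Lambda\geq1$, and a continuous nondecreasing function $b:[0,\infty)\to[0,\infty)$, with $r^{-\xi}b(r)$ nonincreasing and $\Lambda^{-1}\leq b(1)\leq\Lambda$, such that for all $t,x,y,\eta,\eta'$
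\begin{equation}\label{ell}
\Lambda^{-1}Q^0\leq Q_t(x,y;\eta,\eta')\leq\Lambda Q^0,\qquad Q^0=|\eta+\eta'|^2+b(|x-y|)|\eta-\eta'|^2 .
\end{equation}
\end{assumption}

Taking $x=y$, and $\eta'=0$ or $\eta'=-\eta$, we see that $a\asymp I$ and $2a-\sigma\sigma^*\asymp b(0)I$. So \eqref{parab} holds exactly when $b(0)>0$. \emph{None of our constants depends on $b(0)$.} The time scale attached to a length $h$ is $\tau(h)=h^2/b(h)$. It satisfies
\begin{equation}\label{tau}
(h/h')^2\leq\tau(h)/\tau(h')\leq(h/h')^{2-\xi}\qquad\text{for }0<h\leq h'.
\end{equation}

When $b(0)>0$, equation \eqref{SPDE} has a unique variational solution for each initial value in $L_2$, see \cite{KR}. In general we use the Wiener chaos solution of \cite{LJR}, in the following form (cf. \cite{DGP}).

\begin{definition}\label{def}
Let $u_0\in L_2(\T^d)$ be nonrandom. For $\eps\in(0,1/2]$ let $u^\eps$ be the variational solution of \eqref{SPDE} with $\sigma$ replaced by $\sqrt{1-\eps}\,\sigma$. The solution of \eqref{SPDE} is $u_t=\lim_{\eps\to0}u^\eps_t$, the limit being taken in $L_2(\Omega\times\T^d)$.
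\end{definition}

Lemma \ref{lem:kernel} shows that the limit exists and that it is the variational solution if $b(0)>0$. It also shows that
$$
u_t(x)=\int p_{0,t}(x,y)u_0(y)\,dy
$$
for a random kernel $p$, the fundamental solution. This formula extends the definition to random initial values in $L_1$. Our first theorem holds in the whole range $\xi<2$.

\begin{theorem}\label{thm:sup}
\begin{enumerate}[(i)]
\item Let $u$ be a solution with nonrandom $u_0\in L_2$. For all $t\geq0$ and $h\in(0,1]$,
$$
E\|u_t\|_2^2-E\|u_{t+\tau(h)}\|_2^2\asymp E\,\omega_h(u_t)^2 .
$$
Moreover, $E\|u_t-\bar u_0\|_2^2\leq Ce^{-ct}\|u_0-\bar u_0\|_2^2$, and
$$
c\|u_0-\bar u_0\|_2^2-C\omega_h(u_0)^2\leq\frac1{\tau(h)}\int_0^\infty E\,\omega_h(u_t)^2\,dt\leq C\|u_0-\bar u_0\|_2^2 .
$$
\item For $t\in(0,1]$ and integers $n\geq1$, $E\|p_{0,t}\|_\infty^n\leq(Cn/t)^{Cn}$.
\end{enumerate}
\end{theorem}

For $b(r)=r^\xi$, part (i) says that every nonconstant solution dissipates its energy and has exactly $1-\xi/2$ derivatives in the mean square sense. This is the Obukhov--Corrsin exponent. The next two theorems are our main results.

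\begin{theorem}\label{thm:harnack}
Let $\xi<1$, $t>0$, and $\gamma=\frac{1-\xi}{(2d+4)(2-\xi)}$. For every $N\geq1$, with probability at least $1-C(d,\xi,\Lambda,t)N^{-\gamma}$,
\begin{equation}\label{twosided}
e^{-N}\leq p_{0,t}(x,y)\leq e^N\qquad\text{for almost all }x,y .
\end{equation}
On this event every nonnegative solution satisfies $\operatorname{ess\,sup}u_t\leq e^{2N}\operatorname{ess\,inf}u_t$.
\end{theorem}

\begin{theorem}\label{thm:holder}
Let $\xi<1$ and $n\geq1$. There is $\alpha=\alpha(d,\xi,\Lambda,n)>0$ with the following property. For $0<t_0<T$ there is a random variable $\mathcal N$, with $E\mathcal N^n\leq C(d,\xi,\Lambda,n,t_0,T)$, such that every solution has a modification satisfying
$$
\|u\|_{C^\alpha([t_0,T]\times\T^d)}\leq\mathcal N\|u_0\|_1 .
$$
\end{theorem}

The exponent $1$ in Theorem \ref{thm:harnack} cannot be increased.

\begin{theorem}\label{thm:finite}
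Let $b(r)=r^\xi$ with $1<\xi<2$, and let $1<\beta<1/(2-\xi)$. For each $y\in\T^d$ and $t\in(0,1]$, with probability at least $1-C\exp(-ct^{\beta(2-\xi)-1})$, the function $p_{0,t}(\cdot,y)$ vanishes almost everywhere outside a random ball of radius $2t^\beta$. Here $c$ and $C$ depend also on $\beta$. In particular, $P(\operatorname{ess\,inf}p_{0,t}=0)\to1$ as $t\to0$.
\end{theorem}

Finally, the degenerate case occurs with finite dimensional noise.

\begin{theorem}\label{thm:shear}
For every $d\geq2$ and $\xi\in(0,2)$ there are finitely many time-independent vector fields $\sigma^k\in C^{\xi/2}(\T^d)$ such that $\sigma$ and $a=\sigma\sigma^*/2$ satisfy Assumption \ref{as} with $b(r)=r^\xi$, and such that the following holds. If $X$ is a weak solution of the uniformly elliptic equation
\begin{equation}\label{SDE}
dX_t=-\sigma^k(X_t)\,dw^k_t,\qquad X_0=y,
\end{equation}
then for $t>0$ the conditional law of $X_t$ given $(w_r)_{r\leq t}$ has the density $p_{0,t}(\cdot,y)$.
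\end{theorem}

Thus \eqref{SDE} has no strong solution from any starting point, although the H\"older exponent of $\sigma$ may be arbitrarily close to $1$. (In dimension one, examples with exponent below $1/2$ are due to Barlow \cite{Bar}.) When $\xi<1$, Theorem \ref{thm:harnack} shows that knowing the whole driving path rules out no region of the torus for $X_t$.

\begin{remark}
Bounded measurable coefficients satisfying \eqref{parab} satisfy \eqref{ell} with $b\equiv1$. If \eqref{ell} holds for $a$, then it holds for $a+\kappa I$, $\kappa\in[0,1]$, with $b+\kappa$ in place of $b$ and $\Lambda+1$ in place of $\Lambda$. Hence Theorems \ref{thm:sup}--\ref{thm:holder} are uniform in the molecular diffusivity $\kappa$.
\end{remark}

\begin{remark}\label{rem:suff}
Suppose that $2a=\sigma\sigma^*$ is bounded, that the constant fields $e_1,\dots,e_d$ are among the $\sigma^k$, and that
\begin{equation}\label{incr}
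\sum_k\big((\sigma^k_t(x)-\sigma^k_t(y))\cdot\eta\big)^2\asymp|x-y|^\xi|\eta|^2 .
\end{equation}
Then \eqref{ell} holds with $b(r)=r^\xi$. Indeed,
$$
4Q=\sum_k\big((\sigma^k(x)+\sigma^k(y))\cdot(\eta+\eta')+(\sigma^k(x)-\sigma^k(y))\cdot(\eta-\eta')\big)^2,
$$
which gives the upper bound. The constant fields give $Q\geq|\eta+\eta'|^2$, and the triangle inequality then gives $|x-y|^\xi|\eta-\eta'|^2\leq CQ$.
\end{remark}

\section{Preliminaries}

We extend the coefficients to $t<0$ by their values at $t=0$, and we take the Wiener processes to be two-sided. The first lemma is a special case of the heat kernel estimates of Sturm \cite{St2}, \cite{St3}, which extend those of \cite{Gri} and \cite{SC} to time-dependent Dirichlet forms.

\begin{lemma}\label{lem:sturm}
Let $g$ be a continuous Riemannian metric on $\T^{2d}$, with distance $\varrho$ and balls $\mathcal B(X,r)$. Suppose that, with respect to Lebesgue measure, for all $X$, $r>0$, and smooth $F$,
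$$
|\mathcal B(X,2r)|\leq C_0|\mathcal B(X,r)|,\qquad
\inf_{m\in\R}\int_{\mathcal B(X,r)}|F-m|^2\leq C_0r^2\int_{\mathcal B(X,C_0r)}|dF|_g^2 .
$$
Let $A_t(X)$ be measurable symmetric matrices with $C_0^{-1}|\zeta|_g^2\leq A_t\zeta\cdot\zeta\leq C_0|\zeta|_g^2$ for all covectors $\zeta$. Then $\D_tF=\dv(A_t\nabla F)$ has a fundamental solution $\Gamma_{s,t}(X;Y)$, continuous in $(X,Y)$ for $s<t$, and
$$
\frac{c\,e^{-C\varrho(X,Y)^2/(t-s)}}{|\mathcal B(X,\sqrt{t-s})|}\leq\Gamma_{s,t}(X;Y)\leq\frac{C\,e^{-c\varrho(X,Y)^2/(t-s)}}{|\mathcal B(X,\sqrt{t-s})|},
$$
with $c$ and $C$ depending only on $C_0$. The same bounds hold with $\mathcal B(Y,\sqrt{t-s})$ in the denominators.
\end{lemma}

For $z\in\T^d$ and $\rho>0$ put $\phi_z(\rho)=\rho/\sqrt{b(|z|+\rho)}$. Note that $\phi_0^2=\tau$, and that
\begin{equation}\label{phi}
(\rho'/\rho)^{1-\xi/2}\leq\phi_z(\rho')/\phi_z(\rho)\leq\rho'/\rho\qquad\text{for }\rho\leq\rho'.
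\end{equation}

\begin{lemma}\label{lem:geom}
Let $b(0)>0$. The metric $|dx|^2+|dz|^2/b(|z|)$ on $\T^d\times\T^d$ satisfies the doubling and Poincar\'e inequalities of Lemma \ref{lem:sturm} with $C_0=C_0(d,\xi,\Lambda)$, and
$$
\varrho\big((x,z),(x',z')\big)\asymp|x-x'|+\phi_z(|z-z'|).
$$
\end{lemma}

\begin{proof}
On the closure of $B=B(z,\rho)$ we have
\begin{equation}\label{bcomp}
b(|z|+\rho)\,\Psi^{-2}\leq b(|\cdot|)\leq b(|z|+\rho),\qquad\Psi(z'')=\Big(\frac{|z|+\rho}{|z''|}\Big)^{\xi/2}.
\end{equation}
For $\rho\leq\sqrt d$, the average of $\Psi$ over a radius of $B$ and the average of $\Psi^d$ over $B$ are at most $C$. Indeed, if $\rho\leq|z|/2$, then $\Psi\leq3$. Otherwise $|z|+\rho\leq3\rho$, and the singularities are integrable because $\xi/2<1$.

Let $\rho=|z-z'|$. A path from $z$ to $z'$ has a piece of Euclidean length $\rho$ in the closure of $B$, so its length in the metric $|dz|^2/b$ is at least $\phi_z(\rho)$. A shortest Euclidean segment has length at most $C\phi_z(\rho)$. This proves the formula for $\varrho$. By \eqref{phi}, $\mathcal B((x,z),r)$ lies between the boxes
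$$
B(x,cr)\times B(z,c\phi_z^{-1}(r))\quad\text{and}\quad B(x,Cr)\times B(z,C\phi_z^{-1}(r)),
$$
and doubling follows.

Now let $\rho<1/4$. The Sobolev--Poincar\'e inequality, H\"older's inequality, and \eqref{bcomp} give
\begin{align*}
\inf_m\int_B|F-m|^2&\leq C\|\nabla F\|^2_{L_{2d/(d+2)}(B)}\\
&\leq C\Big(\int_Bb^{-d/2}\Big)^{2/d}\int_Bb|\nabla F|^2\leq C\phi_z(\rho)^2\int_Bb|\nabla F|^2 .
\end{align*}
For $\rho\geq1/4$ the same holds with $\T^d$ in place of $B$. The variance under a product measure is at most the sum of the averaged variances in the two factors. So the Poincar\'e inequality holds on boxes, and therefore, with an enlarged ball on the right, on balls.
\end{proof}

The next lemma collects everything we use about \eqref{SPDE} in the proofs of Theorems \ref{thm:sup}--\ref{thm:finite}.

\begin{lemma}\label{lem:kernel}
The limit in Definition \ref{def} exists. There are measurable random fields $p_{s,t}(x,y)$, $s<t$, depending only on the increments of $w$ on $[s,t]$, such that the solution starting from $f$ at time $s$ is $S_{s,t}f=\int p_{s,t}(\cdot,y)f(y)\,dy$. Set
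$$
\Gamma_{s,t}(x,x';y,y')=E\,p_{s,t}(x,y)p_{s,t}(x',y').
$$
Then the following hold for all $x,y,y'$.
\begin{enumerate}[(a)]
\item Almost surely, $p_{s,t}(x,\cdot)$ and $p_{s,t}(\cdot,y)$ are probability densities, and $p_{r,t}(x,y)=\int p_{s,t}(x,x')p_{r,s}(x',y)\,dx'$ for $r<s<t$.
\item If $t-s=\tau(h)$ with $h\leq1$, then
$$
ch^{-d}I_{|y-y'|\leq h}\leq\int\Gamma_{s,t}(x,x;y,y')\,dx\leq Ch^{-d}e^{-c(|y-y'|/h)^{2-\xi}}.
$$
\item For $\rho>0$ and $z=y-y'$,
\begin{gather*}
\iint_{|x-x'-z|\geq\rho}\Gamma_{s,t}(x,x';y,y')\,dx\,dx'\leq Ce^{-c\phi_z(\rho)^2/(t-s)},\\
\int_{|x-y|\geq\rho}Ep_{s,t}(x,y)\,dx\leq Ce^{-c\rho^2/(t-s)} .
\end{gather*}
\end{enumerate}
The fields $\hat p_{s,t}(x,y)=p_{-t,-s}(y,x)$ also satisfy (a)--(c).
\end{lemma}

\begin{proof}
First let $b(0)>0$, and let $S_{s,t}$ be the variational solution map. It preserves constants and, since $\dv\sigma^k=0$, integrals. For the same reason $(\sigma^k\cdot\nabla u,u)=0$, so by It\^o's formula the norm of $u=Sf$ in $L_\infty(L_2)\cap L_2(H^1)$ on a bounded time interval has a nonrandom bound. It\^o's formula for $\|u^-\|_2^2$, as in \cite[Lemma 3.5]{DG17}, shows that $S_{s,t}$ preserves nonnegativity.

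Let $u=Sf$, $v=Sf'$, and $U_t(x,x')=Eu_t(x)v_t(x')$. Then $U\in C(L_2)\cap L_2(H^1)$ on $\T^{2d}$. For smooth $\varphi$ and $\psi$, the It\^o correction in $d[(u,\varphi)(v,\psi)]$ is
\begin{multline*}
(\sigma^k\cdot\nabla u,\varphi)(\sigma^k\cdot\nabla v,\psi)\\
=-\tfrac12(\sigma^k\cdot\nabla u,\varphi)(v,\sigma^k\cdot\nabla\psi)-\tfrac12(u,\sigma^k\cdot\nabla\varphi)(\sigma^k\cdot\nabla v,\psi).
\end{multline*}
Taking expectations, we find that $U$ is the weak solution of $\D_tU=\dv(A_t\nabla U)$, where $A_t$ is the matrix of the form $Q_t/2$.

Change variables from $(x,x')$ to $(x',z)$, $z=x-x'$, which preserves Lebesgue measure. In the new variables $Q^0$ is comparable to $|\nabla_{x'}U|^2+b(|z|)|\nabla_zU|^2$. Hence Lemmas \ref{lem:sturm} and \ref{lem:geom} apply. Let $\Gamma$ be the fundamental solution they provide.

Let $\chi_\delta$ be a nonnegative mollifier and $p^\delta(x,y)=(S_{s,t}\chi_\delta(\cdot-y),\chi_\delta(\cdot-x))$. Since $\Gamma$ is continuous,
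$$
Ep^\delta(x,y)p^{\delta'}(x',y')\to\Gamma_{s,t}(x,x';y,y')
$$
uniformly as $\delta,\delta'\to0$. So $p^\delta(x,y)$ converges in $L_2(\Omega)$, uniformly in $(x,y)$. The limit $p_{s,t}$ is mean square continuous, is the kernel of $S_{s,t}$, and has second moments $\Gamma$. Property (a) follows from the corresponding properties of $p^\delta$ and from uniqueness of solutions.

Let $t-s=\tau(h)$ with $h\leq2$. The ball of radius $\sqrt{t-s}$ about a diagonal point has measure $\asymp(t-s)^{d/2}h^d$. The squared distance from $(x,x)$ to $(y,y')$ is $\asymp|x-y'|^2+\tau(|y-y'|)$. Integrating the bounds of Lemma \ref{lem:sturm} in $x$ and using \eqref{tau} gives (b). By doubling, the integral of $\Gamma$ over $\{\varrho\geq R\sqrt{t-s}\}$ is at most $Ce^{-cR^2}$, which gives (c). The bounds of Lemma \ref{lem:sturm} are symmetric in $X$ and $Y$, so the same proof works for $\hat p$.

Now let $b$ be general. The coefficients $a$, $\sqrt{1-\eps}\,\sigma$ satisfy Assumption \ref{as} with $b+\eps$ in place of $b$, and with a constant independent of $\eps$. Let $p^{(\eps)}$ be their kernels. For fixed $s<t$, $Ep^{(\eps)}_{s,t}(x,y)^2$ is bounded uniformly in $\eps,x,y$ by Lemmas \ref{lem:sturm} and \ref{lem:geom}.

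Let $\eps'<\eps$ and $\vartheta^2=(1-\eps)/(1-\eps')$. Drive the $\eps'$-equation by $\vartheta w+\sqrt{1-\vartheta^2}\,\tilde w$, with $\tilde w$ an independent copy of $w$. The conditional expectation of its solution given $w$ solves the $\eps$-equation. By Mehler's formula, the $n$-th Wiener chaos component of $p^{(\eps)}_{s,t}(x,y)$ is therefore $(1-\eps)^{n/2}$ times a random variable not depending on $\eps$. Hence $p^{(\eps)}_{s,t}(x,y)$ converges boundedly in $L_2(\Omega)$ for every $(x,y)$, and (a)--(c) pass to the limit. If $b(0)>0$ we may take $\eps'=0$, so the limit is the kernel constructed first.
\end{proof}

Any estimate that is derived from (a)--(c) and from independence on disjoint time intervals holds for $\hat p$ as well. We refer to this as \emph{reversing time}.

We record some consequences. By (a), $S_{s,t}$ is a contraction in every $L_q$, preserves integrals, and satisfies $(S_{s,t}f)^+\leq S_{s,t}f^+$. By (b) and \eqref{tau},
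\begin{equation}\label{L2}
E\|p_{s,t}(\cdot,y)\|_2^2\leq Ch^{-d}\qquad\text{if }t-s\geq\tau(h)/2,\ h\leq1 .
\end{equation}
If $t-s\leq\tau(h)$, $z=y-y'$, and $\rho\geq\max(h,|z|/2)$, then $\phi_z(\rho)^2\geq\tau(\rho)/9$. So (c) and \eqref{tau} give
\begin{equation}\label{tail}
\iint_{|x-x'-z|\geq\rho}\Gamma_{s,t}(x,x';y,y')\,dx\,dx'\leq Ce^{-c(\rho/h)^{2-\xi}}.
\end{equation}
Consequently, for $t-s\leq\tau(h)$ and every $q>0$,
\begin{equation}\label{mom}
\iint\Big(1+\frac{|x-x'|}h\Big)^q\Gamma_{s,t}(x,x';y,y')\,dx\,dx'\leq C_q\Big(1+\frac{|y-y'|}h\Big)^q .
\end{equation}

The last lemma of this section is our energy inequality.

\begin{lemma}\label{lem:energy}
Let $t-s=\tau(h)$, $h\leq1$, and let $f\in L_2(\Omega\times\T^d)$ be independent of $p_{s,t}$. Then
$$
E\|f\|_2^2-E\|S_{s,t}f\|_2^2\asymp E\,\omega_h(f)^2 .
$$
\end{lemma}

\begin{proof}
By conditioning we may assume that $f$ is nonrandom. The kernel $k(y,y')=\int\Gamma_{s,t}(x,x;y,y')\,dx$ is symmetric and has integral $1$ in each variable. Hence
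$$
\|f\|_2^2-E\|S_{s,t}f\|_2^2=\frac12\iint k(y,y')|f(y)-f(y')|^2\,dy\,dy'.
$$
The function $\omega(z)=\|f(\cdot+z)-f\|_2$ is subadditive. Therefore $\omega(z)\leq(1+|z|/h)\omega_h(f)$, and the upper bound follows from (b). For $|z|\leq h$, average $\omega(z)^2\leq2\omega(z')^2+2\omega(z-z')^2$ over $|z'-z/2|\leq h/2$. This gives $\omega_h(f)^2\leq Ch^{-d}\int_{|z'|\leq h}\omega(z')^2dz'$, and the lower bound follows from (b) as well.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:sup}]
(i) The first claim is Lemma \ref{lem:energy} with $f=u_t$. Let $F(t)=E\|u_t-\bar u_0\|_2^2$, a nonincreasing function. Since $\omega_1(f)\geq c\|f-\bar f\|_2$, we get $F(t+\tau(1))\leq(1-c)F(t)$, and so $F$ decays exponentially. Integrating the first claim in $t$ gives
$$
\int_0^\infty E\,\omega_h(u_t)^2dt\asymp\int_0^{\tau(h)}F(t)\,dt .
$$
It remains to note that $F(0)-C\omega_h(u_0)^2\leq F(t)\leq F(0)$ for $t\leq\tau(h)$.

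(ii) Let $\theta=t-s\leq1$ and $\beta=(2-\xi)/4$, and choose $\nu>1$ with $H^\beta\subset L_{2\nu}$. For $f\in L_2$ put $G(r)=E\|S_{s,r}f\|_2^2$. By Lemma \ref{lem:energy},
$$
E\|S_{s,r}f\|_{H^\beta}^2\leq C\|f\|_2^2+C\sum_{j\geq0}4^{j\beta}\big(G(r)-G(r+\tau(2^{-j}))\big).
$$
The integral of the right-hand side over $r\in(s,t)$ is at most $C\|f\|_2^2$, because $\tau(2^{-j})\leq C2^{-j(2-\xi)}$. As $S_{r,t}$ is a contraction in $L_{2\nu}$, it follows that $E\|S_{s,t}f\|_{2\nu}^2\leq C\theta^{-1}\|f\|_2^2$.

Apply this on the second half of $[s,t]$ to the kernel of the first half, which is independent of it and satisfies \eqref{L2}. We obtain
$$
E\|S_{s,t}\|_{2\to2\nu}^2\leq\int E\|p_{s,t}(\cdot,y)\|_{2\nu}^2\,dy\leq C\theta^{-C}.
$$
Since $|Sf|^m\leq S|f|^m$ for $m\geq1$, we have $\|S\|_{2m\to2m\nu}\leq\|S\|_{2\to2\nu}^{1/m}$. Split $[s,t)$ into consecutive intervals of lengths $2^{-j-1}\theta$, $j\geq0$, with solution maps $S_j$. By independence and Jensen's inequality,
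$$
E\|S_{s,t}\|_{2\to\infty}^2\leq E\prod_{j\geq0}\|S_j\|_{2\to2\nu}^{2\nu^{-j}}\leq\prod_{j\geq0}\big(C(2^j/\theta)^C\big)^{\nu^{-j}}\leq C\theta^{-C}.
$$
Reversing time gives the same bound for $\|S_{s,t}\|_{1\to2}$. Hence $E\|S_{s,t}\|_{1\to\infty}\leq C\theta^{-C}$.

Finally, split $[0,t]$ into $n$ equal intervals, with solution maps $S_j$. By the Riesz--Thorin theorem, $\|S_j\|_{q\to q'}\leq\|S_j\|_{1\to\infty}^{1/n}$ whenever $1/q-1/q'=1/n$. So $\|p_{0,t}\|_\infty^n=\|S_{0,t}\|^n_{1\to\infty}\leq\prod_j\|S_j\|_{1\to\infty}$, and (ii) follows by independence.
\end{proof}

Theorems \ref{thm:harnack} and \ref{thm:holder} both rest on the following weak Harnack inequality, which holds uniformly over all scales.

\begin{lemma}\label{lem:weak}
Let $\xi<1$, $h\leq1$, and $t-s\geq\tau(h)$. With $\gamma$ as in Theorem \ref{thm:harnack}, for all $y,y'$ and $M\geq2$,
$$
\Delta:=E\int\big(p_{s,t}(x,y')-Mp_{s,t}(x,y)\big)^+dx\leq C\Big(1+\frac{|y-y'|}h\Big)(\log M)^{-\gamma}.
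$$
\end{lemma}

\begin{proof}
Take $s=0$ and write $T=\tau(h)$, $R_0=1+|y-y'|/h$, $f_r=p_{0,r}(\cdot,y)$, and $g_r=p_{0,r}(\cdot,y')$. We use parameters $R\geq1$, $\ell\in(0,h]$, $\eps\in(0,1)$, and $r\in[T/2,T]$, which will be chosen at the end.

\emph{Step 1: reduction to the set where $f_r$ is small.} Let $A=\{h^df_r\leq\eps\}$. Since $(Sv)^+\leq Sv^+$, we have $\Delta\leq E\int(g_r-Mf_r)^+$. Outside $A$ the integrand is at most $h^dg_r^2/(M\eps)$. So by \eqref{L2},
$$
\Delta\leq\frac C{M\eps}+E\iiint I_A(x)g_r(x)f_r(x')f_r(x_0)\,dx\,dx'\,dx_0 .
$$
Put $B=B(x_0,Rh)$. We remove three parts of the triple integral.
\begin{itemize}
\item The part where $x\notin B$ or $x'\notin B$ has expectation at most $CR_0/R$, by \eqref{mom} with $q=1$.
\item The part where $g_r(x)>Rh^{-d}$ or $f_r(x')>Rh^{-d}$ has expectation at most $C/R$, by \eqref{L2}.
\item The part where $x'\in B\cap A$ is at most $\eps h^{-d}|B|\leq C\eps R^d$.
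\end{itemize}
This leaves
\begin{equation}\label{step1}
\Delta\leq\frac C{M\eps}+\frac{CR_0}R+C\eps R^d+\frac{R^2}{h^{2d}}\,E\int f_r(x_0)\,|B\cap A|\,|B\setminus A|\,dx_0 .
\end{equation}

\emph{Step 2: the isoperimetric inequality.} Define
\begin{gather*}
\psi_r=S_{0,r}I_{B(y,8Rh)},\qquad v_r=\Big(\psi_r-\frac{h^df_r}{4\eps}\Big)^+,\\
D=\{\psi_r<1/2\}\cup\{\eps<h^df_r\leq4\eps\}.
\end{gather*}
Then $0\leq\psi_r\leq1$. Outside $D$ we have $v_r\geq1/4$ on $A$ and $v_r=0$ off $A$. Therefore, for all $x,x'$,
$$
|I_A(x)-I_A(x')|\leq16|v_r(x)-v_r(x')|^2+I_D(x)+I_D(x').
$$
Let $z\in\R^d$ with $|z|\leq2Rh$, and let $n=\lceil2Rh/\ell\rceil$. For $x\in B$ the points $x+jz/n$, $0\leq j\leq n$, lie in $B'=B(x_0,3Rh)$. Hence
$$
\int_B|I_A(x)-I_A(x+z)|\,dx\leq n\big(16\,\omega_\ell(v_r)^2+2|D\cap B'|\big).
$$
The integral of the left-hand side over $|z|\leq2Rh$ is at least $|B\cap A||B\setminus A|$. So the last term of \eqref{step1} is at most
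\begin{equation}\label{step2}
CR^{d+3}\,\frac h\ell\,h^{-d}\Big(E\,\omega_\ell(v_r)^2+E\int f_r(x_0)|D\cap B'|\,dx_0\Big).
\end{equation}

\emph{Step 3: averaging over times and levels.} Let $m\geq1$ be an integer. We average \eqref{step1} over $r=T/2+j\tau(\ell)$, $0\leq j\leq T/(2\tau(\ell))$, and over $\eps=4^{-i}$, $m<i\leq2m$. By \eqref{tau} there are at least $\frac12(h/\ell)^{2-\xi}$ values of $r$.

We have $0\leq v_{r+\tau(\ell)}\leq S_{r,r+\tau(\ell)}v_r$. Lemma \ref{lem:energy} thus gives
$$
cE\,\omega_\ell(v_r)^2\leq E\|v_r\|_2^2-E\|v_{r+\tau(\ell)}\|_2^2 .
$$
The sum over $r$ telescopes, and $\|v_{T/2}\|_2^2\leq\int\psi_{T/2}\leq C(Rh)^d$. So the average of $E\omega_\ell(v_r)^2$ is at most $C(Rh)^d(\ell/h)^{2-\xi}$.

The sets $\{\eps<h^df_r\leq4\eps\}$ are disjoint for different $i$. Their average measure in $B'$ is therefore at most $C(Rh)^d/m$.

Finally, $|B'\cap\{\psi_r<1/2\}|\leq2\int_{B'}(1-\psi_r)$, and
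\begin{align*}
E\int f_r(x_0)\int_{B'}(1-\psi_r)\,dx\,dx_0
&=\int_{|z|\geq8Rh}\iint_{|x-x_0|<3Rh}\Gamma_{0,r}(x,x_0;y+z,y)\,dx\,dx_0\,dz\\
&\leq C\int_{|z|\geq8Rh}e^{-c|z|/h}\,dz\leq Ch^de^{-cR},
\end{align*}
where we used \eqref{tail} with $\rho=|z|/2$. Inserting these three bounds in \eqref{step1} and \eqref{step2}, we obtain
$$
\Delta\leq\frac{C16^m}M+\frac{CR_0}R+C4^{-m}R^d+CR^{2d+3}\Big[\Big(\frac\ell h\Big)^{1-\xi}+\frac h\ell\Big(\frac1m+e^{-cR}\Big)\Big].
$$

Since $\Delta\leq1$, we may assume $M\geq e^{10}$. Using $\xi<1$, choose
$$
R=\Big(\frac{\log M}{10}\Big)^\gamma,\qquad\frac h\ell=R^{(2d+4)/(1-\xi)},\qquad m=\lceil R^{1/\gamma}\rceil .
$$
Then $m\geq R^{2d+4}h/\ell$ and $16^m\leq M^{3/5}$. Every term above is at most $CR_0/R$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harnack}]
Here the constants depend also on $t$. Let $p_1,p_2,p_3$ be the kernels of the first, second, and last thirds of $[0,t]$, and let $Z=\{(x,y):p_2(x,y)\leq1/(2M)\}$. Since $\int p_2(x,y')\,dy'=1$, Jensen's inequality and Lemma \ref{lem:weak} give
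\begin{align*}
E|Z|&\leq2E\iint(1-Mp_2)^+\\
&\leq2E\iiint\big(p_2(x,y')-Mp_2(x,y)\big)^+dx\,dy\,dy'\leq C(\log M)^{-\gamma}.
\end{align*}
For almost all $(x,y)$, the function $(x',y')\mapsto p_3(x,x')p_1(y',y)$ is a probability density bounded by $\|p_1\|_\infty\|p_3\|_\infty$. Therefore
$$
p_{0,t}(x,y)=\iint p_3(x,x')p_2(x',y')p_1(y',y)\,dx'\,dy'\geq\frac{1-\|p_1\|_\infty\|p_3\|_\infty|Z|}{2M}.
$$
By independence and Theorem \ref{thm:sup}(ii), $E\|p_1\|_\infty\|p_3\|_\infty|Z|\leq C(\log M)^{-\gamma}$. So $p_{0,t}\geq1/(4M)$ almost everywhere, outside an event of probability $C(\log M)^{-\gamma}$. Taking $M=e^N/4$ gives the lower bound in \eqref{twosided}; for bounded $N$ there is nothing to prove. The upper bound follows from Theorem \ref{thm:sup}(ii) and Markov's inequality. On the event \eqref{twosided}, a nonnegative solution satisfies $e^{-N}\bar u_0\leq u_t\leq e^N\bar u_0$.
\end{proof}

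\begin{proof}[Proof of Theorem \ref{thm:holder}]
We may increase $n$, and we take $n\geq3$. Let $s=t_0/2$ and $q=4(d+2)$. Consider the $L_1$-valued random field $V_t(x)=p_{s,t}(x,\cdot)$, $t>s$, and set
$$
\Theta(t,h)=\sup_{x,x'}\frac{E\|V_t(x)-V_t(x')\|_1^n}{(1+|x-x'|/h)^q}\leq2^n .
$$
We claim that there is $L\geq2$ such that, for all $n\geq n_0(d,\xi,\Lambda)$,
\begin{equation}\label{decay}
\Theta(t,h/L)\leq L^{-q/2}\,\Theta(t-\tau(h),h)\qquad\text{whenever }h\leq1,\ t-\tau(h)>s.
\end{equation}

Put $r=t-\tau(h)$, $\mu=p_{r,t}(x,\cdot)-p_{r,t}(x',\cdot)$, and $m=\int\mu^+=\int\mu^-\leq1$. If $m=0$, then $V_t(x)=V_t(x')$. Otherwise
$$
V_t(x)-V_t(x')=\frac1m\iint\mu^+(y)\mu^-(y')\big(V_r(y)-V_r(y')\big)\,dy\,dy'.
$$
Apply Jensen's inequality for the probability density $\mu^+(y)\mu^-(y')/m^2$, and use $\mu^+\leq p_{r,t}(x,\cdot)$ and $\mu^-\leq p_{r,t}(x',\cdot)$. This gives
$$
\|V_t(x)-V_t(x')\|_1^n\leq m^{n-2}\iint p_{r,t}(x,y)p_{r,t}(x',y')\|V_r(y)-V_r(y')\|_1^n\,dy\,dy'.
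$$
Since $V_r$ is independent of $p_{r,t}$,
\begin{align*}
E\|V_t(x)-V_t(x')\|_1^n&\leq\Theta(r,h)\,E\Big[m^{n-2}\iint p_{r,t}(x,y)p_{r,t}(x',y')\Big(1+\frac{|y-y'|}h\Big)^qdy\,dy'\Big]\\
&\leq C_1\Theta(r,h)\big(Em^{2n-4}\big)^{1/2}\Big(1+\frac{|x-x'|}h\Big)^q .
\end{align*}
In the last step we used the Cauchy--Schwarz inequality and the time reversal of \eqref{mom} with exponent $2q$. The constant $C_1$ does not depend on $n$.

Choose $L\geq2$ with $C_12^q\leq L^{q/2}$. If $|x-x'|\geq h$, then $1+|x-x'|/h\leq\frac2L(1+L|x-x'|/h)$, and we get the bound required in \eqref{decay}.

Let $|x-x'|<h$. By the time reversal of Lemma \ref{lem:weak}, outside an event of probability $C(\log M)^{-\gamma}$ we have $\int(p_{r,t}(x',\cdot)-Mp_{r,t}(x,\cdot))^+\leq1/2$. In that case
$$
1-m=\int p_{r,t}(x',\cdot)\wedge p_{r,t}(x,\cdot)\geq\frac1M\int p_{r,t}(x',\cdot)\wedge Mp_{r,t}(x,\cdot)\geq\frac1{2M}.
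$$
Hence $Em^{2n-4}\leq C(\log M)^{-\gamma}+e^{-(n-2)/M}$. Choosing first $M$ and then $n_0$ large, we get $C_12^q(Em^{2n-4})^{1/2}\leq L^{-q/2}$ for $n\geq n_0$. This proves \eqref{decay}.

Let $h_0=\min(1,t_0/(8\Lambda))$ and $h_j=h_0L^{-j}$. Since $\tau(h)\leq\Lambda h$ for $h\leq1$, we have $\sum_j\tau(h_j)\leq t_0/4$. Iterating \eqref{decay} gives $\Theta(t,h_j)\leq2^nL^{-jq/2}$ for $t\geq t_0$. With constants that now depend also on $n$ and $t_0$, it follows that
$$
E\|V_t(x)-V_t(x')\|_1^n\leq C|x-x'|^{q/2}\qquad\text{for }t\geq t_0 .
$$
For $t'>t\geq t_0$ we have $V_{t'}(x)-V_t(x)=\int p_{t,t'}(x,y)(V_t(y)-V_t(x))\,dy$. By Jensen's inequality, independence, and the time reversal of Lemma \ref{lem:kernel}(c),
$$
E\|V_{t'}(x)-V_t(x)\|_1^n\leq C\int Ep_{t,t'}(x,y)|x-y|^{q/2}\,dy\leq C|t'-t|^{q/4}.
$$

As $q/4=d+2$, Kolmogorov's criterion provides a modification of $V$ whose norm $\mathcal N_0$ in $C^\alpha([t_0,T]\times\T^d;L_1)$, with $\alpha=1/(2n)$, satisfies $E\mathcal N_0^n\leq C$. Finally, $u_t(x)=\int V_t(x)(y)u_s(y)\,dy$ and $\|u_s\|_\infty\leq\|p_{0,s}\|_\infty\|u_0\|_1$. So we may take $\mathcal N=\mathcal N_0\|p_{0,s}\|_\infty$. The two factors are independent, and Theorem \ref{thm:sup}(ii) finishes the proof.
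\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Put $\theta_j=2^{-j}t$, $\ell_j=\theta_j^\beta$, and
$$
\eps=\tfrac12(1-2^{1-\beta})>0,\qquad\vartheta=1-\beta(2-\xi)>0 .
$$
The dyadic subintervals of $[0,t]$ of length $\theta_j$ are said to be of generation $j$. Fix a large $J$. A \emph{particle} is a process on the times $\theta_J\Z$ which, given $w$, is a Markov chain moving from $x$ at time $r$ to a point with density $p_{r,r+\theta_J}(\cdot,x)$. Distinct particles are conditionally independent given $w$, so any two of them form a Markov chain with transition density $\Gamma$.

Write $Z_I\in\T^d$ for the increment of a path $Z$ over an interval $I$. Suppose that two particles $U,U'$ are within distance $3\ell_j$ at the left end of an interval $I$ of generation $j$ or $j+1$. By Lemma \ref{lem:kernel}(c), the conditional probability that $|(U-U')_I|>\eps\ell_j$ is at most
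$$
\pi_j=C\exp(-c\ell_j^{2-\xi}/\theta_j)=C\exp(-c\theta_j^{-\vartheta}).
$$

For each $j\leq J$ fix an $\eps\ell_j$-net in $\T^d$ with at most $C\ell_j^{-d}$ points. For each interval $I$ of generation $j$, start one particle from each point of this net at the left end of $I$. Call these particles the \emph{markers} of $I$.

Let $G_1$ be the following event. For every interval $I$ of generation $j<J$, each half $I'$ of $I$, and all markers $U$ of $I$ and $U'$ of $I'$ that are within $3\ell_j$ at the left end of $I'$, we have $|(U-U')_{I'}|\leq\eps\ell_j$. Then, uniformly in $J$,
$$
P(G_1^c)\leq C\sum_j2^j\ell_j^{-2d}\pi_j\leq Ce^{-ct^{-\vartheta}}.
$$

Let $Y$ be one more particle, started from $y$ at time $0$. Call an interval $I$ of generation $j$ \emph{good} if $|(Y-U)_I|\leq\ell_j$ for every marker $U$ of $I$ that starts within $\eps\ell_j$ of $Y$. Let $G_2$ be the event that all intervals of generation $J$ are good. Then
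$$
P(G_2^c)\leq\delta_J:=C2^J\ell_J^{-d}\pi_J,\qquad\delta_J\to0\ \text{ as }J\to\infty .
$$

We claim that on $G_1$ an interval $I$ of generation $j<J$ is good whenever both of its halves $I_1,I_2$ are. Let $U$ be a marker of $I$ starting within $\eps\ell_j$ of $Y$. Let $U^i$ be a marker of $I_i$ starting within $\eps\ell_{j+1}$ of $Y$. At the left end of $I_1$ we have $|U-U^1|\leq3\ell_j$, so
$$
|(Y-U)_{I_1}|\leq|(Y-U^1)_{I_1}|+|(U^1-U)_{I_1}|\leq\ell_{j+1}+\eps\ell_j .
$$
At the left end of $I_2$ we then have $|U-U^2|\leq2\eps\ell_j+(1+\eps)\ell_{j+1}\leq3\ell_j$, so the same bound holds for $|(Y-U)_{I_2}|$. Hence $|(Y-U)_I|\leq(2^{1-\beta}+2\eps)\ell_j=\ell_j$, as claimed.

Thus $[0,t]$ is good on $G_1\cap G_2$. If $U$ is a marker of $[0,t]$ starting within $\eps\ell_0$ of $y$, then $|Y_t-U_t|<2t^\beta$ on this event. Given $w$ and all the markers, $Y_t$ has density $p_{0,t}(\cdot,y)$, and $G_1$ is determined by the markers. So the random variable
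$$
\mu=\min_{x_0}\int_{|x-x_0|\geq2t^\beta}p_{0,t}(x,y)\,dx,
$$
which does not depend on $J$, satisfies $E\mu I_{G_1}\leq\delta_J$. It follows that $P(\mu>\sqrt{\delta_J})\leq Ce^{-ct^{-\vartheta}}+\sqrt{\delta_J}$. Letting $J\to\infty$ proves the first claim. The second follows from it by Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shear}]
By Assouad's embedding theorem \cite{Ass} there is a map $W=(W_1,\dots,W_m):\T^1\to\R^m$ with $|W(r)-W(r')|\asymp|r-r'|^{\xi/2}$. Let $n_i=e_i$ for $1\leq i\leq d$, and $n_0=e_1+\dots+e_d$. Let $(v_{ij})_j$ be an orthonormal basis of $n_i^\perp$, and let $\Pi_i$ be the orthogonal projection onto $n_i^\perp$. Take as the $\sigma^k$ the constant fields $e_1,\dots,e_d$ and all the shear flows $v_{ij}W_l(n_i\cdot x)$.

These fields are divergence free. With $z=x-y$, the left-hand side of \eqref{incr} is comparable to
$$
\sum_{i=0}^d\operatorname{dist}(n_i\cdot z,\Z)^\xi\,|\Pi_i\eta|^2 .
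$$
Any $d$ of the $n_i$ form a basis of $\Z^d$, so $\operatorname{dist}(n_i\cdot z,\Z)\geq c|z|$ for at least two indices $i\neq i'$. Also $|\Pi_i\eta|^2+|\Pi_{i'}\eta|^2\geq c|\eta|^2$. This proves \eqref{incr}, and Remark \ref{rem:suff} applies.

Each $\sigma^k$ is constant along its own direction, so $\D_ia^{ij}=0$. The approximations in Definition \ref{def}, and hence their limit, therefore satisfy
$$
d(u_r,\varphi)=(u_r,a^{ij}\D_{ij}\varphi)\,dr-(u_r,\sigma^k\cdot\nabla\varphi)\,dw^k_r
$$
for smooth $\varphi$. This applies to $u_r=p_{0,r}(\cdot,y)$ for $r>0$. For a nonrandom step function $g=(g^k)$ let $\mathcal Z_r=\exp(\int_0^rg^kdw^k-\frac12\int_0^r|g|^2)$. Define probability measures by
$$
\mu_r(\varphi)=E\mathcal Z_r(p_{0,r}(\cdot,y),\varphi),\qquad\mu'_r(\varphi)=E\mathcal Z_r\varphi(X_r).
$$
By It\^o's formula both solve
$$
\frac d{dr}\mu_r(\varphi)=\mu_r\big(a^{ij}\D_{ij}\varphi-g^k_r\,\sigma^k\cdot\nabla\varphi\big).
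$$
Both tend to $\delta_y$ as $r\to0$; for $\mu_r$ this follows from Lemma \ref{lem:kernel}(c). The coefficients are H\"older continuous in $x$ and piecewise constant in $r$, and $a$ is uniformly elliptic. By Schauder theory the backward equation has a piecewise classical solution for smooth terminal data, and testing with it gives $\mu_t=\mu'_t$. The variables $\mathcal Z_t$ span a dense subspace of the square integrable functionals of $(w_r)_{r\leq t}$. Hence $E[\varphi(X_t)\mid(w_r)_{r\leq t}]=(p_{0,t}(\cdot,y),\varphi)$.
\end{proof}

\begin{remark}
Three questions remain open here. At $\xi=1$ the energy inequality is compatible with indicator functions of sets of finite perimeter, and neither Lemma \ref{lem:weak} nor Theorem \ref{thm:finite} applies. For $\xi>1$, Theorem \ref{thm:finite} excludes Harnack's inequality but does not decide continuity. Finally, we used that the coefficients are nonrandom in order to close the equation for second moments and to reverse time. By conditioning, the results extend to coefficients independent of $w$, but the method does not cover general predictable ones.
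\end{remark}

\end{document}
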